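\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, mathrsfs}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\bA{\mathbb{A}}
\def\bB{\mathbb{B}}
\def\E{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\jj{\mathfrak{j}}
\def\LL{\mathfrak{L}}
\def\spect{\mathsf{s}}
\def\Coh{\operatorname{Coh}}
\def\Fl{\operatorname{Fl}}
\def\Res{\operatorname{Res}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\Eu{\operatorname{Eu}}
\def\ch{\operatorname{ch}}
\def\vir{\mathrm{vir}}
\def\pt{\mathrm{pt}}

\begin{document}

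\title{The Donaldson ring of a Riemann surface in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebraic Donaldson invariants of $\Sigma\times\P^1$ define a deformation of the cohomology ring of the moduli space of flat connections on a Riemann surface $\Sigma$. It is the algebro-geometric counterpart of the instanton Floer ring of $\Sigma\times S^1$. We compute this ring for every genus $g\geq 1$, every rank $N$ and every degree coprime to $N$. It is a twisted cocenter of the cohomological Hall algebra of $\Sigma$, and its spectrum is the set of solutions to a Pell equation on the $SU(N)$ Seiberg-Witten curve. The relations hold in the Donaldson invariants of every surface that has $\Sigma$ as a fiber. In rank two we recover the eigenvalues found by Mu\~noz. In rank three there are already eigenvalues away from the maximally degenerate curves.
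\end{abstract}

\maketitle

\section{Introduction}

According to the Atiyah-Floer Conjecture \cite{At}, gauge theory in dimensions three and four should be governed by the moduli space of flat connections on a surface. For the group $SU(2)$, Manolescu and Woodward \cite{MW} discuss two smooth models of this space: the extended moduli space, and the moduli space for a bundle of odd degree. They ask how Lagrangian Floer homology in such spaces compares with instanton homology and with Heegaard Floer homology. For the second model there are now good answers. Daemi, Fukaya and Lipyanskiy \cite{DFL} identified its Floer homology with framed instanton homology. For rational homology spheres, the latter has been identified with Heegaard Floer homology by way of sutured manifolds \cite{SHF}.

Sutured instanton homology \cite{KM} rests on one calculation. Let $\Sigma$ be a closed Riemann surface of genus $g\geq1$, let $N\geq 2$ and $d$ be coprime, and set
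$$M=\Bigl\{(A_1,B_1,\dots,A_g,B_g)\in SU(N)^{2g}\ \Big|\ \prod_{i=1}^g[A_i,B_i]=e^{2\pi i d/N}I\Bigr\}\Big/SU(N).$$
This is also the moduli space of stable bundles of rank $N$ with a fixed determinant of degree $d$. For $N=2$, Mu\~noz \cite{Mu} computed the instanton Floer ring of $\Sigma\times S^1$, which deforms $H^*(M)$. This ring is the algebra of tautological classes, modulo the relations that hold in the Donaldson invariants of $\Sigma\times S^2$. The sutured theory works because its extreme eigenvalues are simple.

Both sides of the Atiyah-Floer Conjecture have versions for $SU(N)$; see \cite{Kr}, \cite{DX}, \cite{WW}. However, the analog of Mu\~noz's calculation has been missing. For $N=3$, Daemi-Xie \cite{DX} and Daemi-Iida-Scaduto \cite{DIS} determined enough of the spectrum to build a sutured theory. We know of no computation of the whole ring for any $N\geq3$, whether in gauge theory, in symplectic geometry or in algebraic geometry.

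In this paper we compute the ring in all ranks, with the Donaldson invariants understood in the algebro-geometric sense of \cite{Mo}.

The ring is defined as follows. Let $\Coh_\tau$ be the stack of coherent sheaves on $\Sigma$ of rank and degree $\tau=(r,e)$, and let $\cH_\tau=H^*(\Coh_\tau;\C)$. Let $V$ be the universal sheaf on $\Coh_{N,d}\times\Sigma$, and $\omega\in H^2(\Sigma)$ the class of a point. The algebra $\bA$ of tautological classes is the quotient of $\cH_{N,d}$ obtained by setting $c_1(V)=d\omega$. Holomorphic spheres of degree $k$ in $M$ are bundles on $\Sigma\times\P^1$. They lie in a compact moduli space $Q_k$ of torsion-free sheaves, and restriction to a fiber maps $Q_k$ to $\Coh_{N,d}$. The Donaldson invariant is
$$\Phi:\bA[q]\to\C[q],\qquad \Phi(f)=\sum_kq^k\int_{[Q_k]^\vir}f,$$
and the {\em Donaldson ring} is
$$A=\bA[q]\big/\{f\mid \Phi(fh)=0\text{ for all }h\}.$$
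For $q\in\C^*$ we write $A_q$ for its specialization.

Extensions of sheaves define an associative product $*$ on $\bigoplus_\tau\cH_\tau$, the Hall product. For $\tau=(r,e)$ and $\tau'=(r',e')$, put $\langle\tau,\tau'\rangle=r'e-re'$. Our first result says that Donaldson invariants are twisted traces on the Hall algebra, and that this accounts for all the relations.

\begin{theorem}\label{thm:ring}
The ring $A$ is a free $\C[q]$-module, and $A/qA\cong H^*(M)$. The kernel of $\bA[q]\to A$ is spanned over $\C[q]$ by the elements
\begin{equation}\label{eq:comm}
a*b-(-1)^{|a||b|}q^{\langle\tau,\tau'\rangle}\,b*a,\qquad a\in\cH_\tau,\ b\in\cH_{\tau'},
\end{equation}
where $\tau+\tau'=(N,d)$ and $\langle\tau,\tau'\rangle>0$.
\end{theorem}

These relations hold in the Donaldson invariants of any surface with $\Sigma$ as a fiber (Proposition~\ref{prop:trace}). In Theorem~\ref{thm:pres} we turn them into an explicit presentation on the Atiyah-Bott generators, which are the K\"unneth components of the coefficients of
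$$T(\sigma)=\sigma^N-c_1(V)\sigma^{N-1}+\dots+(-1)^Nc_N(V).$$

From the presentation we find all simultaneous eigenvalues of the generators. Set $\kappa=(-q)^N$. For a polynomial $t(\sigma)=\sigma^N+u_2\sigma^{N-2}+\dots+u_N$, consider the curve
$$C_t=\{(\sigma,y)\in\C\times\C^*\mid y+\kappa/y=t(\sigma)\}.$$
This is the Seiberg-Witten curve of $SU(N)$ gauge theory \cite{AF}, \cite{KLYT}. Let $\cO$ be its coordinate ring, and let a bar denote the involution $y\mapsto\kappa/y$. Put $R=y-\bar y$. The ideal $\jj=(t',R)\subset\cO$ cuts out the singular points of $C_t$.

\begin{theorem}\label{thm:spec}
The algebra homomorphisms $A_q\to\C$ are in bijection with the pairs $(t,H)$, where $H$ is a rational function on $C_t$ such that:
\begin{enumerate}
\item[(i)] $H=\sigma^d(1+O(\sigma^{-1}))$ at the end of $C_t$ where $y\to\infty$;
\item[(ii)] $H\bar H=(-1)^{(N-1)(g-1)}(-q)^d$;
\item[(iii)] $\jj^gH\subset\cO$.
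\end{enumerate}
The homomorphism corresponding to $(t,H)$ takes $T$ to $t-(RH'/H)\,\omega$, where $H'=dH/d\sigma$.
\end{theorem}

Condition (ii) is a Pell equation. Its simplest solutions lie on the rational curves given by the Chebyshev polynomials $t_\beta$, where
$$t_\beta(z+\beta^2/z)=z^N+\beta^{2N}/z^N,\qquad\beta^{2N}=\kappa.$$
Let $\alpha=N\,c_2(V)/[\Sigma]$. On $M$ this is the ample generator of $H^2$, and $c_1(M)=2\alpha$.

\begin{theorem}\label{thm:cheb}
Exactly $(2g-1)^{N-1}$ points of the spectrum of $A_q$ lie over Chebyshev polynomials. If $g\geq2$, then at $2^{N-1}$ explicit such points the generalized eigenspace is one-dimensional. At two of these,
$$\alpha=\pm2N(g-1)\cot\Bigl(\frac{\pi}{2N}\Bigr)\sqrt q.$$
\end{theorem}

For $N=2$ these are all the points, and the eigenvalues are those of Mu\~noz. In higher rank there can be others, so that the eigenvalues of the point classes depend on the genus; see Example~\ref{ex:three}.

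We emphasize that these theorems are about the algebro-geometric invariants. For $N\geq3$ we do not compare them with the invariants defined by anti-self-dual connections or by stable maps. The expected comparison is the following.

\begin{conjecture}\label{conj}
The ring $A$ is isomorphic to the small quantum cohomology ring of $M$, and the $U(N)$ instanton Floer ring of $\Sigma\times S^1$ from \cite{DX} is a product of $N$ copies of $A_1$.
\end{conjecture}

We discuss this, and the origins of the methods, in Section~\ref{sec:compare}.

\section{Moduli spaces}

\subsection{Notation}
Cohomology is taken with complex coefficients. Interchanging two classes introduces the Koszul sign, which we suppress from now on. We fix a point $x_0\in\Sigma$ and a basis $\eta_1,\dots,\eta_{2g}$ of $H^1(\Sigma)$, and put $K=(2g-2)\omega$.

For a Laurent series in $w^{-1}$, we let $[\,\cdot\,]_-$ be the part with negative exponents, and $\Res_w$ the coefficient of $w^{-1}$. The residue is unchanged by translations of $w$. For a $K$-theory class $W$ of rank $r$ we write
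$$c_w(W)=\sum_{i\geq0}(-1)^ic_i(W)w^{r-i}.$$

\subsection{The Hall algebra}
Let $\tau=(r,e)$, where either $r>0$, or $r=0$ and $e>0$. The stack $\Coh_\tau$ is smooth and connected, and its cohomology in any given degree can be computed on an open substack of finite type. We use the following known facts.

\begin{theorem}[Heinloth \cite{He}, Atiyah-Bott \cite{AB}]\label{thm:known}
(a) The ring $\cH_\tau$ is generated by the K\"unneth components of the Chern classes of the universal sheaf. If $r>0$, the components of positive degree generate it freely.

(b) The restriction from $\cH_\tau$ to the cohomology of the semistable locus $\Coh^{ss}_\tau$ is onto.

(c) The quotient of $H^*(\Coh^{ss}_{N,d})$ obtained by setting $c_1(V)=d\omega$ is $H^*(M)$.
\end{theorem}

Let $\Fl_{\tau,\tau'}$ be the stack of short exact sequences with subsheaf of type $\tau$ and quotient of type $\tau'$. It is a vector bundle stack over $\Coh_\tau\times\Coh_{\tau'}$, so it is smooth and has cohomology $\cH_\tau\otimes\cH_{\tau'}$. The middle term gives a map
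$$\pi:\Fl_{\tau,\tau'}\to\Coh_{\tau+\tau'}.$$
This is a relative Quot scheme, hence proper, and the dimensions of its source and target differ by
$$\chi(\tau,\tau')=rr'(1-g)-\langle\tau,\tau'\rangle.$$
The Hall product is $a*b=\pi_*(a\otimes b)$; compare \cite{KS}, \cite{SS}. It has degree $|a|+|b|-2\chi(\tau,\tau')$. It is associative, because both triple products are push-forwards from the stack of three-step filtrations.

The direct sum of sheaves makes $\cH_\tau\otimes\cH_{\tau'}$ into a module over $\cH_{\tau+\tau'}$. By the projection formula, both $a\otimes b\mapsto a*b$ and $a\otimes b\mapsto b*a$ are module maps. Since the Chern character is additive, Theorem~\ref{thm:known}(a) shows that this module is generated by $\cH_\tau\otimes1$, and also by $1\otimes\cH_{\tau'}$.

\begin{lemma}\label{lem:hall}
(a) If $\tau$ has positive rank, the kernel of $\cH_\tau\to H^*(\Coh_\tau^{ss})$ is the sum of the subspaces $\cH_{\tau_1}*\cH_{\tau_2}$ with $\tau_1+\tau_2=\tau$ and $\langle\tau_1,\tau_2\rangle>0$.

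(b) The Hall algebra is generated by $\cH_{0,1}$ and the spaces $\cH_{1,e}$.
\end{lemma}

\begin{proof}
(a) If $\langle\tau_1,\tau_2\rangle>0$, the image of $\pi$ consists of unstable sheaves. This gives one inclusion.

For the other, list the Harder-Narasimhan strata $S_0=\Coh^{ss}_\tau,S_1,\dots$ in an order compatible with the inclusion of their polygons. Then $U_i=S_0\cup\dots\cup S_i$ is open. Let $(\tau_1,\dots,\tau_s)$ be the type of $S_i$. If a sheaf has a filtration of this type, its polygon contains that of $S_i$, with equality only when the filtration is the Harder-Narasimhan one. Thus, over $U_i$, the stack of such filtrations is the smooth closed substack $S_i$. By Theorem~\ref{thm:known}(b), every class on $S_i$ extends to the whole stack of filtrations.

By the Gysin sequence, a class that vanishes on $U_{i-1}$ therefore agrees on $U_i$ with an element of $\cH_{\tau_1}*\dots*\cH_{\tau_s}$. We subtract this element and continue. The codimension of $S_i$ tends to infinity, so in a fixed degree the process ends.

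(b) Take $\tau_1=(1,e)$ with $e\ll0$ if $\tau$ has rank at least two, and $\tau_1=(0,1)$ if $\tau$ has rank zero and degree at least two. Then $\pi:\Fl_{\tau_1,\tau-\tau_1}\to\Coh_\tau$ is dominant. A suitable determinant line bundle is ample on its generic fiber, so a power of the first Chern class of this bundle pushes forward to a nonzero constant. The image of $\pi_*$ is an ideal, so it is all of $\cH_\tau$. The claim follows by induction.
\end{proof}

\subsection{Products with a point}
We have $\Coh_{0,1}=\Sigma\times B\mathbb{G}_m$. The universal sheaf is a line bundle $\ell$ of weight one supported on the diagonal, and $\cH_{0,1}=H^*(\Sigma)[w]$ with $w=c_1(\ell)$.

\begin{lemma}\label{lem:point}
Let $\tau$ have rank $r>0$, with universal sheaf $W$. For $p\in\cH_{0,1}$ we have, in $\cH_\tau$,
$$1*p=\int_\Sigma\Res_w\frac{p}{c_w(W)},\qquad p*1=(-1)^{r+1}\int_\Sigma\Res_w\ p\,c_{w+K}(W).$$
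\end{lemma}

\begin{proof}
Over an open substack of finite type, choose a resolution $0\to W_1\to W_0\to W\to0$ by vector bundles of ranks $r_1$ and $r_0$.

The stack of length one quotients is the zero locus of $W_1\to\ell$ in the bundle of quotient lines $\ell$ of $W_0$. It has the expected dimension, so its class is $c_w(W_1)$. Push-forward from this projective bundle is $\Res_w(\,\cdot\,/c_w(W_0))$. This gives the first formula.

The sections of $W$ killed by the ideal of a point $x$ form the kernel of $W_1(x)|_x\to W_0(x)|_x$. Hence the stack of length one subsheaves is the zero locus of $\ell\to W_0\otimes T\Sigma$ in the bundle of lines $\ell\subset W_1\otimes T\Sigma$. Again it has the expected dimension, and its class is $(-1)^{r_0}c_{w+K}(W_0)$. Push-forward is now $(-1)^{r_1-1}\Res_w(\,\cdot\,/c_{w+K}(W_1))$.
\end{proof}

\subsection{Products with a line bundle}
Let $\cP_e=\Coh_{1,e}^{ss}$ be the stack of line bundles of degree $e$. Using $x_0$, we identify it with $P\times B\mathbb{G}_m$, where $P$ is the Jacobian of $\Sigma$. Then $H^*(\cP_e)=H^*(P)[\sigma]$, and the universal line bundle $L$ has first Chern class
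$$\lambda=\sigma+e\omega+\xi,\qquad\xi\in H^1(P)\otimes H^1(\Sigma),\quad\xi^2=-2\theta\omega.$$
Here $\theta$ is the class of the theta divisor. The classes $\xi_i=\int_\Sigma\eta_i\xi$ form a basis of $H^1(P)$. The determinant is a retraction $\det:\Coh_{1,e}\to\cP_e$.

Suppose that a perfect complex $W$ of rank $r$ is the product of a complex $W^\circ$ of weight zero with the line bundle of class $\pm\sigma$. Its Euler class is
$$\Eu(W)=\sum_ic_i(W^\circ)(\pm\sigma)^{r-i}.$$
This is an invertible Laurent series in $\sigma^{-1}$, and is multiplicative in $W$. We set
$$F_e=\frac1{\Eu(\RHom_\Sigma(V,L))}\in\bigl(\cH_{N,d}\otimes H^*(P)\bigr)((\sigma^{-1}))$$
and
$$\delta_e=\chi\bigl((1,e),(N-1,d-e)\bigr)=d-Ne-(N-1)(g-1).$$

\begin{lemma}\label{lem:line}
The following hold in $\cH_{N,d}$.

(a) For $\gamma\in H^*(\cP_e)$, we have $1*\det^*\gamma=\int_P\Res_\sigma\gamma F_e$.

(b) If $|\gamma|<2\delta_e$, then $\det^*\gamma*1=0$. If $e\ll0$ and $\gamma=[\pt]\sigma^{\delta_e-g}$, then $\det^*\gamma*1=(-1)^{\delta_e-g}$.
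\end{lemma}

\begin{proof}
(a) Let $\mathcal Y$ be the stack of nonzero maps $V\to L$. Over an open substack of finite type, represent the weight zero factor of $\RHom(V,L)$ by a complex of vector bundles $W_0\to W_1$. Then $\mathcal Y$ is the zero locus of a section of $W_1(1)$ in the bundle of lines in $W_0$, and $\sigma=c_1(\cO(1))$. The right hand side of (a) is the push-forward of $\gamma$ times the Euler class of $W_1(1)$.

The expected dimension of $\mathcal Y$ is that of $\Fl=\Fl_{(N-1,d-e),(1,e)}$, and the surjective maps form an open substack of both. A map with cokernel of length $i$ is a surjection onto a line bundle of degree $e-i$, together with a divisor of degree $i$. The dimension of this locus is smaller than the expected dimension by $(N-1)i$. Hence the Euler class is the fundamental class of $\mathcal Y$, and the surjections are dense in $\mathcal Y$.

A flat family $B$ of sheaves of rank one has a canonical map $B\to\det B$, given by the maximal minors of a two-term resolution. It is an isomorphism where $B$ is locally free. Composing with it defines a proper birational map $\Fl\to\mathcal Y$, which pulls $\gamma$ back to $\det^*\gamma$. This proves (a).

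(b) The product has degree $|\gamma|-2\delta_e$, which gives the first claim. For the second, we restrict to a stable bundle $V_0$ and a point $L_0\in P$. For $e\ll0$ the fiber of $\pi$ over $V_0$ is a projective bundle over $P$, with fiber $\P(\Hom(L_0,V_0))$ of dimension $\delta_e-g$. On this fiber $\sigma$ is minus the hyperplane class.
\end{proof}

The series $F_e$ can be written in terms of $Y(\sigma)=c_\sigma(V)$. Let $y$ be the restriction of $Y$ to $x_0$, and expand
$$\log Y=\log y+\sum_il_i\eta_i+l_\omega\omega.$$

\begin{lemma}\label{lem:grr}
Let $f=\sigma^d(1+O(\sigma^{-1}))$ be the solution of $f'/f=-l_\omega$. Then
$$F_e=f\,y^{g-1-e}\exp\Bigl(\theta\,\frac{y'}{y}-\sum_il_i\xi_i\Bigr).$$
\end{lemma}

\begin{proof}
With $W=\RHom(V,L)$, we have
$$\log Y=\sum_k\ch_k(V^\vee)\,\partial_\sigma^k\log\sigma,\qquad\log\Eu(W)=\sum_k\ch_k(W^\circ)\,\partial_\sigma^k\log\sigma.$$
By Grothendieck-Riemann-Roch,
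$$\ch(W^\circ)=\int_\Sigma\ch(V^\vee)\bigl(1+\xi+(e+1-g)\omega-\theta\omega\bigr).$$
The four terms in parentheses contribute $-\log f$, $\sum l_i\xi_i$, $(e+1-g)\log y$ and $-\theta y'/y$, respectively, to $\log\Eu(W)$.
\end{proof}

\section{Donaldson invariants}

\subsection{Fibered surfaces}
Let $X$ be a smooth projective surface with a map onto a smooth curve. Assume that the fibers are connected, and that $\iota:\Sigma\to X$ is a smooth fiber. We fix a trivialization of its normal bundle, and a line bundle $\LL$ on $X$ that has degree $d$ on $\Sigma$.

A torsion-free sheaf $\E$ of rank $N$ on $X$ is called {\em admissible} if its restriction to the generic fiber is stable, and $\det\E\cong\LL(m\Sigma)$ for some integer $m$. We define $k(\E)$ by
\begin{equation}\label{eq:k}
c_1(\E)^2-2N\ch_2(\E)=2k(\E)-(N-1)\LL^2.
\end{equation}
Thus $k=Nc_2-(N-1)md$, so $k$ determines $m$ modulo $N$. Tensoring with $\cO(\Sigma)$ preserves $k$ and adds $N$ to $m$. It does not change the restriction of $\E$ to $\Sigma$ or to $X\setminus\Sigma$. We may therefore speak of a single moduli stack $Q_k$ of admissible sheaves with $k(\E)=k$, equipped with an isomorphism $\det\E\cong\LL(m\Sigma)$.

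Since $N$ and $d$ are coprime, there is a polarization for which stability on the generic fiber, slope stability and slope semistability are equivalent for sheaves with these Chern classes \cite[Section 5.3]{HL}. Hence $Q_k$ is a $\mu_N$-gerbe over a projective scheme. It has a quasi-smooth derived structure, whose tangent complex is the trace-free part of $\RHom(\E,\E)[1]$; see \cite{STV}. This gives the usual virtual class $[Q_k]^\vir$. Integrals over it differ from those in \cite{Mo} by the factor $1/N$ coming from the gerbe.

Because $\E$ is torsion-free, its derived restriction to $\Sigma$ is a sheaf. We obtain a map $\rho:Q_k\to\Coh_{N,d}$, and $\rho^*$ factors through $\bA$. Let $\spect$ be any polynomial in the classes $\ch_j(\E)/c$, where $c\in H_*(X\setminus\Sigma)$. For $f\in\bA$ we define
$$\Phi_X(f,\spect)=\sum_kq^k\int_{[Q_k]^\vir}\rho^*f\cdot\spect\ \in\C[q,q^{-1}].$$
The sum is finite, because the virtual dimension of $Q_k$ is $2k$ plus a constant.

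\subsection{Elementary modifications}
An elementary modification along $\Sigma$ turns a quotient of the restricted sheaf into a subsheaf. This is the source of all our relations.

\begin{proposition}\label{prop:trace}
If $a\in\cH_\tau$, $b\in\cH_{\tau'}$ and $\tau+\tau'=(N,d)$, then
$$\Phi_X(a*b,\spect)=q^{\langle\tau,\tau'\rangle}\,\Phi_X(b*a,\spect).$$
\end{proposition}

\begin{proof}
Write $\tau'=(r',e')$ and $n=\langle\tau,\tau'\rangle=r'd-Ne'$. Consider the derived fiber products
$$Z=Q_k\times_{\Coh_{N,d}}\Fl_{\tau,\tau'},\qquad Z'=Q_{k-n}\times_{\Coh_{N,d}}\Fl_{\tau',\tau}.$$
They are proper and quasi-smooth. The map $\pi$ is a proper map between smooth stacks, and functoriality of virtual pull-backs gives $[Z]^\vir=\pi^![Q_k]^\vir$. Virtual pull-backs commute with proper push-forwards and base change; see \cite{Ma}, and \cite[Section 3]{Kh} for the version in Borel-Moore homology. Therefore
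$$\int_{[Q_k]^\vir}\rho^*(a*b)\cdot\spect=\int_{[Z]^\vir}(a\otimes b)\cdot\spect,$$
and similarly for $Z'$. It suffices to find an equivalence $Z\simeq Z'$ that matches the integrands.

Consider the derived stack $\mathcal T$ that parametrizes a sheaf $B\in\Coh_{\tau'}$ together with an exact triangle
$$\E'\to\E\to\iota_*B$$
of perfect complexes on $X$. By adjunction, such a triangle is the same as a complex $\E$ with a map $\iota^*\E\to B$. It is also the same as a complex $\E'$ with a map $B\to\iota^!\E'[1]=\iota^*\E'$, where we use the trivialization of the normal bundle. Since $\Sigma$ is a curve, the derived stacks of sheaves and of short exact sequences on $\Sigma$ are the smooth stacks $\Coh$ and $\Fl$. Thus, before the determinants are fixed, $Z$ and $Z'$ are both open substacks of $\mathcal T$.

We check that they have the same points. If $\E$ is torsion-free and $\iota^*\E\to B$ is onto, then $\E'$ is a torsion-free sheaf. Conversely, suppose that $\E'$ is a torsion-free sheaf, so that $\E$ is a sheaf. Applying $\iota^!$ to the triangle gives an exact sequence
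\begin{equation}\label{eq:snake}
0\to\mathcal{H}om(\cO_\Sigma,\E)\to B\to\E'|_\Sigma\to\E|_\Sigma\to B\to0.
\end{equation}
Any torsion in $\E$ embeds in $\iota_*B$. Hence $\E$ is torsion-free if and only if $B\to\E'|_\Sigma$ is injective. The sheaves $\E$ and $\E'$ agree on the generic fiber. Moreover $c_1(\E')=c_1(\E)-r'[\Sigma]$ and $\ch_2(\E')=\ch_2(\E)-e'$, so \eqref{eq:k} gives $k(\E')=k(\E)-n$. The two open substacks therefore coincide.

On the smooth stack $\Coh_{\tau'}\times X$, the determinant of the torsion sheaf $\iota_*B$ has a canonical section with divisor $r'\Sigma$. Hence $\det\E\cong\det\E'\otimes\cO(r'\Sigma)$ over $\mathcal T$, and fixing one determinant is the same as fixing the other. This gives $Z\simeq Z'$.

By \eqref{eq:snake}, the kernel of $\E|_\Sigma\to B$ is the cokernel of $B\to\E'|_\Sigma$. So the classes $a$ and $b$ agree on the two sides. The classes $\spect$ agree because $\E=\E'$ away from $\Sigma$.
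\end{proof}

\subsection{The product surface}
Take $X=\Sigma\times\P^1$, with $\LL$ pulled back from $\Sigma$. Then $\Phi=\Phi_X(\,\cdot\,,1)$ is the invariant from the Introduction.

\begin{lemma}\label{lem:zero}
For this surface, $Q_k$ is empty if $k<0$. The stack $Q_0$ is a $\mu_N$-gerbe over $M$, and its virtual class is its fundamental class.
\end{lemma}

\begin{proof}
The first claim is the Bogomolov inequality. Let $\E\in Q_0$. If its restriction to some fiber were not stable, modifying $\E$ along a destabilizing quotient would give an admissible sheaf with $k<0$. Hence $\E$ defines a map $\P^1\to M$. The ample class $\alpha$ has degree $k(\E)=0$ on this map, so the map is constant. Up to a twist, $\E$ is then the pull-back of a stable bundle. Its obstruction space vanishes by the K\"unneth formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Let $I\subset\bA[q]$ be the span of the elements \eqref{eq:comm}. It is an ideal, because both products are module maps. It is homogeneous if we give $q$ degree $4$. By Proposition~\ref{prop:trace}, $\Phi$ vanishes on $I$, so there is a surjection $\bA[q]/I\to A$.

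By Lemma~\ref{lem:hall}(a) and Theorem~\ref{thm:known}, we have $\bA[q]/(I,q)=H^*(M)$. Let $f_1,\dots,f_m\in\bA$ be homogeneous lifts of a basis of $H^*(M)$. By induction on the degree, they generate $\bA[q]/I$ over $\C[q]$. By Lemma~\ref{lem:zero}, the matrix $\Phi(f_if_j)$ reduces at $q=0$ to $1/N$ times the Poincar\'e pairing of $M$. Its determinant is therefore nonzero, and the $f_i$ are linearly independent over $\C[q]$ in $A$. It follows that $\bA[q]/I=A$, with the $f_i$ as a basis.
\end{proof}

\section{Generators and relations}

From now on we fix $q\in\C^*$, and write $A_q=\bA/I$. For $a\in\cH_\tau$ and $b\in\cH_{\tau'}$ we put $[a,b]=a*b-q^{\langle\tau,\tau'\rangle}b*a$. Since $[b,a]$ is a nonzero multiple of $[a,b]$, the ideal $I$ is spanned by all these commutators with $\tau+\tau'=(N,d)$. For $c\in\cH_{\tau''}$, expanding both sides shows that
\begin{equation}\label{eq:cyclic}
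[a*b,c]=[a,b*c]+q^{\langle\tau,\tau'+\tau''\rangle}[b,c*a].
\end{equation}
By Lemma~\ref{lem:hall}(b), it follows that $I$ is spanned by the commutators whose first entry lies in $\cH_{0,1}$ or in some $\cH_{1,e}$.

\subsection{Relations from points}
Let $J\subset I$ be the ideal spanned by the $[p,b]$ with $p\in\cH_{0,1}$, and let $\bB=\bA/J$.

\begin{lemma}\label{lem:ds}
The algebra $\bB$ is the free graded commutative algebra on the K\"unneth components of $c_2(V),\dots,c_N(V)$. The higher Chern classes are determined in $\bB$ by
\begin{equation}\label{eq:ds}
Y(\sigma)+\frac{\kappa}{Y(\sigma-K)}=T(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
The ideal $J$ is generated by the elements $p*1-q^N\,1*p$. By Lemma~\ref{lem:point}, these span the same space as the components of the coefficients of $[Y(w+K)+\kappa/Y(w)]_-$. After a translation, the relations say that the left hand side of \eqref{eq:ds} is a polynomial. That polynomial must be $T$, the polynomial part of $Y$. For each $i>N$, the coefficient of $\sigma^{N-i}$ in \eqref{eq:ds} expresses $c_i(V)$ in terms of lower Chern classes. The claim now follows from Theorem~\ref{thm:known}(a).
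\end{proof}

\subsection{Relations from line bundles}
By Lemmas~\ref{lem:grr} and~\ref{lem:ds}, $F_e$ is an explicit series with coefficients in $\bB\otimes H^*(P)$.

\begin{theorem}\label{thm:pres}
The ring $A_q$ is the quotient of $\bB$ by the relations
\begin{align}
\int_P\Res_\sigma\gamma F_e&=0&&\text{for all $e$ and all $\gamma\in H^*(P)[\sigma]$ with }|\gamma|<2\delta_e,\label{eq:rel1}\\
\int_P\Res_\sigma[\pt]\sigma^{\delta_e-g}F_e&=(-1)^{\delta_e-g}q^{d-Ne}&&\text{for }e\ll0.\label{eq:rel2}
\end{align}
\end{theorem}

To prove this, we define an $\cH_{N,d}$-linear map
$$D:\cH_{1,e}\otimes\cH_{N-1,d-e}\to\bB,\qquad D(h\otimes b)=[h,b].$$
The images of these maps span $I/J$. The {\em excess} of a homogeneous element $c$ of the source is $|c|-2\delta_e$. For $p\in\cH_{0,1}$, Equation~\eqref{eq:cyclic} gives
\begin{align}
D\bigl((h*p)\otimes b\bigr)&=D\bigl(h\otimes(p*b)\bigr),\label{eq:move1}\\
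D\bigl((p*h)\otimes b\bigr)&=q^ND\bigl(h\otimes(b*p)\bigr).\label{eq:move2}
\end{align}
In \eqref{eq:move1} the two arguments of $D$ have the same excess. In \eqref{eq:move2}, passing from left to right lowers the degree by $2N$ and the excess by $4N$.

For $\gamma\in H^*(\cP_e)$, write $D_e(\gamma)=D(\det^*\gamma\otimes1)$. Let $I_m\subset\bB$ be the ideal generated by all the $D_e(\gamma)$ with $|\gamma|-2\delta_e\leq m$.

\begin{lemma}\label{lem:reduce}
If $c$ has excess at most $m$, then $D(c)\in I_m$. If in addition $c=h\otimes1$, with $h$ vanishing on $\cP_e$, then $D(c)\in I_{m-1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hall}, the classes in $\cH_{1,e}$ that vanish on $\cP_e$ form the subspace $\cH_{0,1}*\cH_{1,e-1}$. The image of $\det^*$ is a complement to it. We prove the first claim by induction on $|c|$. By linearity over $\cH_{N,d}$ we may take $c=h\otimes1$. If $h=\det^*\gamma$ there is nothing to prove. If $h\in\cH_{0,1}*\cH_{1,e-1}$, we apply \eqref{eq:move2} and the inductive hypothesis. The second claim follows from the first and \eqref{eq:move2}.
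\end{proof}

\begin{lemma}\label{lem:excess}
For $m>0$ we have $I_m=I_{m-1}$. The ideal $I_0$ is generated by $I_{-1}$ and the elements $D_e([\pt]\sigma^{\delta_e-g})$ with $e\ll0$.
\end{lemma}

\begin{proof}
Let $m\geq0$, and let $\Lambda:\bB\to\C$ be a linear map that vanishes on $I_{m-1}$. For each $e$ there is a unique class $\Gamma_e\in\sigma^{-1}H^*(P)[\sigma^{-1}]$, homogeneous of degree $2g-2-2\delta_e-m$, such that
$$\Lambda(D_e(\gamma))=\int_P\Res_\sigma\gamma\,\Gamma_e\qquad\text{whenever }|\gamma|=2\delta_e+m.$$
We will find a recursion for the $\Gamma_e$ and solve it.

Let $\mu:\cP_{e-1}\times\Sigma\to\cP_e$ be the map $(L,x)\mapsto L(x)$. Given $\gamma\in H^*(\cP_e)$ and $\eta\in H^*(\Sigma)$, pull the class $\eta\cdot\mu^*\gamma$ back to $\Coh_{1,e-1}\times\Coh_{0,1}$ by the determinant and the support. Write the result as $\sum h_j\otimes p_j$. Determinants are multiplicative in exact sequences, so the projection formula and Lemma~\ref{lem:point} give
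$$\sum h_j*p_j=\Bigl(\int_\Sigma\eta\Bigr)\det{}^*\gamma.$$
Let $B$ be the universal sheaf of rank one. In the module $\cH_{1,e-1}\otimes\cH_{N-1,d-e+1}$, the class of the universal sheaf of rank $N-1$ is $V-B$. Hence Lemma~\ref{lem:point} also gives
$$\sum h_j\otimes(p_j*1)=(-1)^N\int_\Sigma\det{}^*(\eta\cdot\mu^*\gamma)\,\Res_w\frac{c_w(V)}{c_w(B)}.$$

Suppose that this element has excess $m$, and apply $\Lambda\circ D$ to it. By Lemma~\ref{lem:reduce}, we may discard the multiples of classes of positive degree in $\cH_{N,d}$. This replaces $c_w(V)$ by $c_w(V_0)=w^N-d\omega w^{N-1}$, where $V_0$ is any fixed bundle of type $(N,d)$. By the same lemma, we may then replace $c_w(B)$ by $w-\lambda$. The residue becomes $c_\lambda(V_0)$, and \eqref{eq:move1} yields
$$\Bigl(\int_\Sigma\eta\Bigr)\int_P\Res_\sigma\gamma\,\Gamma_e=(-1)^N\int_{P\times\Sigma}\Res_\sigma\ \eta\cdot\mu^*\gamma\cdot c_\lambda(V_0)\,\Gamma_{e-1}.$$
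In all other degrees both sides of this equation vanish.

The map $(L,x)\mapsto(L(x),x)$ is an isomorphism, and $\mu^*\sigma=\sigma+\omega$. Hence the classes $\eta\cdot\mu^*\gamma$ span $H^*(\cP_{e-1}\times\Sigma)$, and the left hand side above is their pairing with $\mu^*\Gamma_e$. We conclude that
\begin{equation}\label{eq:rec}
\mu^*\Gamma_e=(-1)^N\bigl[c_\lambda(V_0)\,\Gamma_{e-1}\bigr]_-.
\end{equation}
For $e\ll0$ the brackets have no effect, for reasons of degree.

The recursion without brackets has the invertible solution
$$\Gamma^0_e=\Eu(\RHom(L,V_0))^{-1},$$
which has degree $2g-2-2\delta_e$. Indeed, in $K$-theory $\RHom(L(x),V_0)$ is $\RHom(L,V_0)$ minus the fiber of $V_0\otimes L^{-1}$ at $x$. So for $e\ll0$ the ratios $U_e=\Gamma_e/\Gamma_e^0\in H^*(P)[\sigma^{\pm1}]$ satisfy $\mu^*U_e=U_{e-1}\otimes1$.

We have $\mu^*\xi_i=\xi_i+\eta_i'$ for some basis $\eta_i'$ of $H^1(\Sigma)$. The component of the last equation in $H^1(\Sigma)$ says that $\partial U_e/\partial\xi_i=0$ for all $i$. Its component in $H^2(\Sigma)$ then says that $\partial U_e/\partial\sigma=0$. Thus $U_e$ is a constant. On the other hand, it is homogeneous of degree $-m$.

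If $m>0$, it follows that $\Gamma_e=0$ for $e\ll0$, and then for all $e$ by \eqref{eq:rec}. Since $\Lambda$ was arbitrary, the $D_e(\gamma)$ of excess $m$ lie in $I_{m-1}$. If $m=0$, the same conclusion $\Gamma_e=0$ holds provided that $\Lambda$ also kills $D_e([\pt]\sigma^{\delta_e-g})$ for $e\ll0$, because $[\pt]\sigma^{\delta_e-g}$ pairs with $\Gamma^0_e$ to give $\pm1$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pres}]
By Lemma~\ref{lem:reduce}, $I/J$ is the union of the ideals $I_m$. By Lemma~\ref{lem:excess}, it is generated by the $D_e(\gamma)$ of negative excess and by the $D_e([\pt]\sigma^{\delta_e-g})$ with $e\ll0$. We have
$$D_e(\gamma)=\det{}^*\gamma*1-q^{Ne-d}\,1*\det{}^*\gamma.$$
By Lemma~\ref{lem:line}, these generators give the relations \eqref{eq:rel1} and \eqref{eq:rel2}.
\end{proof}

\section{The spectrum}

\subsection{The spectral curve}
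Let $S$ be either $\C$ or $\C[\varepsilon]/(\varepsilon^2)$, where $\varepsilon$ may be even or odd. By Lemma~\ref{lem:ds}, a parity-preserving homomorphism $\bB\to S$ is the same as a choice of
$$T=t+\sum_it_i\eta_i+t_\omega\omega.$$
Here $t-\sigma^N$, $t_i$ and $t_\omega+d\sigma^{N-1}$ are polynomials over $S$ of degree at most $N-2$. The $t_i$ are odd and the other two are even. We keep the names $y$ and $F_e$ for the images of these series, and put $\bar y=\kappa/y$ and $R=y-\bar y$.

\begin{lemma}\label{lem:F}
We have $y+\bar y=t$. If $H=\sigma^d(1+O(\sigma^{-1}))$ is the solution of $H'/H=-t_\omega/R$, then
$$F_e=R^{g-1}H\,y^{-e}\exp\Bigl(\frac{\theta t'-\sum_it_i\xi_i}{R}\Bigr).$$
\end{lemma}

\begin{proof}
Products of odd elements vanish in $S$, so $Y=y(1+\sum l_i\eta_i+l_\omega\omega)$. The components of \eqref{eq:ds} are
$$t=y+\bar y,\qquad t_i=Rl_i,\qquad t_\omega=Rl_\omega+(2g-2)\,\bar yy'/y.$$
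Also $t'=Ry'/y$ and $R'=ty'/y$, so that $R'/R-y'/y=2\bar yy'/(yR)$. Hence
$$-l_\omega=-\frac{t_\omega}{R}+(g-1)\Bigl(\frac{R'}R-\frac{y'}y\Bigr).$$
Thus $f=H(R/y)^{g-1}$ in Lemma~\ref{lem:grr}, and the formula follows.
\end{proof}

Let $\cO_S=S[\sigma]+S[\sigma]R\subset S((\sigma^{-1}))$. This ring contains $y$ as a unit. Over $\C$ the polynomial $t^2-4\kappa$ is never a square, so
$$\cO_S\cong S[\sigma,R]/(R^2-t^2+4\kappa).$$
For $S=\C$ this is the coordinate ring $\cO$ of the irreducible curve $C_t$.

\begin{lemma}\label{lem:decay}
If the homomorphism $\bB\to S$ factors through $A_q$, then $RF_0\in\cO_S\otimes H^*(P)$.
\end{lemma}

\begin{proof}
Let $G$ be a component of $F_0$ in a homogeneous basis of $H^*(P)$. Write $Gy^m=p_m+r_m$, where $p_m$ is a polynomial and $r_m=[Gy^m]_-$. The relations \eqref{eq:rel1} for $e=-m$ show that $r_m=O(\sigma^{-N-1})$ for large $m$. For such $m$, the series $tr_m$ has no polynomial part. Taking negative parts in the identity $tGy^m=Gy^{m+1}+\kappa Gy^{m-1}$, we get $tr_m=r_{m+1}+\kappa r_{m-1}$. Equivalently,
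$$r_{m+1}-\bar yr_m=y\,(r_m-\bar yr_{m-1}).$$
The series $r_{m+1}-\bar yr_m$ all have negative degree, whereas multiplication by $y$ raises degrees by $N$. Hence they vanish for large $m$. It follows that $RGy^m=p_{m+1}-\bar yp_m$, which lies in $\cO_S$.
\end{proof}

\subsection{The Pell equation}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Take $S=\C$, so that $t_i=0$. By Lemma~\ref{lem:F},
$$F_e=\sum_{l=0}^g\frac{\theta^l}{l!}\,G_{l,e},\qquad G_{l,e}=(t')^lR^{g-1-l}H\,y^{-e}.$$
If the homomorphism factors through $A_q$, then Lemma~\ref{lem:decay} says that $(t')^lR^{g-l}H\in\cO$ for $0\leq l\leq g$. So $H$ is a rational function on $C_t$ that satisfies (i) and (iii).

Now suppose only that the series $H$ is a rational function satisfying (iii). We claim that \eqref{eq:rel1} then holds, and that \eqref{eq:rel2} is equivalent to (ii).

The function $H'/H=-t_\omega/R$ changes sign under the involution, so $H\bar H$ is a nonzero constant $c$. Since $G_{l,e}\in R^{-1}\cO$, the sum $G_{l,e}+\bar G_{l,e}$ is a polynomial in $\sigma$. Therefore $\Res_\sigma\sigma^jG_{l,e}=-\Res_\sigma\sigma^j\bar G_{l,e}$ for $j\geq0$. Moreover,
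$$\bar G_{l,e}=(t')^l(-R)^{g-1-l}\,c\,H^{-1}\kappa^{-e}y^e=O(\sigma^{g-1-l-\delta_e}).$$
The residue thus vanishes when $j+g-l<\delta_e$, and this is \eqref{eq:rel1}. For $l=0$ and $j=\delta_e-g$, the residue is $(-1)^gc\,\kappa^{-e}$. So \eqref{eq:rel2} says that
$$c=(-1)^{\delta_e}q^{d-Ne}\kappa^e=(-1)^{(N-1)(g-1)}(-q)^d.$$
This proves the claim.

It remains to see that every pair $(t,H)$ satisfying (i)--(iii) comes from a homomorphism $\bB\to\C$. Put $t_\omega=-RH'/H$. By (ii) this is invariant under the involution, so it is a rational function of $\sigma$. By (ii) and (iii), $H$ has no zeros or poles at smooth points of $C_t$. Hence $t_\omega$ is regular at such points, including the branch points. Near a singular point $\sigma=\sigma_0$ we have $R=O(\sigma-\sigma_0)$ and $H'/H=O((\sigma-\sigma_0)^{-1})$, so $t_\omega$ is bounded there. Thus $t_\omega$ is a polynomial, and by (i) we have $t_\omega=-d\sigma^{N-1}+O(\sigma^{N-2})$. The pair $(t,t_\omega)$ defines the required homomorphism, and it determines $H$.
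\end{proof}

\subsection{Rational spectral curves}

\begin{proof}[Proof of Theorem~\ref{thm:cheb}]
For $t=t_\beta$, the normalization of $C_t$ is given by $\sigma=z+\beta^2/z$ and $y=z^N$. The involution is $z\mapsto\beta^2/z$. The curve has $N-1$ nodes, at
$$\sigma_j=2\beta\cos(\pi j/N),\qquad 1\leq j\leq N-1,$$
and their preimages are the points $z_j^\pm=\beta e^{\pm\pi ij/N}$.

At a node, $\jj$ is the maximal ideal. Condition (iii) then says that $H$ has a pole of order at most $g-1$ on each branch. By (ii), the orders of $H$ on the two branches are opposite. Hence the solutions are the functions
\begin{equation}\label{eq:H}
H=z^d\prod_{j=1}^{N-1}\Bigl(\frac{z-z_j^+}{z-z_j^-}\Bigr)^{r_j},\qquad|r_j|\leq g-1,
\end{equation}
that satisfy (ii). Computing $H\bar H$, we find that (ii) reads
\begin{equation}\label{eq:beta}
\beta^{2d}\exp\Bigl(\frac{2\pi i}N\sum_jjr_j\Bigr)=(-1)^{(N-1)(g-1)}(-q)^d.
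\end{equation}
The ratio $\beta^2/(-q)$ and the sign $(-1)^{(N-1)(g-1)}$ are both $N$-th roots of unity. Since $d$ is coprime to $N$, each vector $(r_j)$ determines exactly one value of $\beta^2$. The only repetition is that $(\beta,(r_j))$ and $(-\beta,(-r_{N-j}))$ give the same pair $(t,H)$. So there are $(2g-1)^{N-1}$ points.

The equation $H'/H=-t_\omega/R$ gives $H=\sigma^d(1+\alpha/(N\sigma)+\cdots)$. Comparing with \eqref{eq:H}, we get
\begin{equation}\label{eq:alpha}
\alpha=-2iN\beta\sum_jr_j\sin(\pi j/N).
\end{equation}
If all $r_j=g-1$, then \eqref{eq:beta} gives $\beta^2=-q$, and \eqref{eq:alpha} gives the two values in the statement.

Now let $g\geq2$, and consider one of the $2^{N-1}$ points at which $|r_j|=g-1$ for all $j$. To show that the local algebra there is $\C$, we show that every lift of the point to a homomorphism $A_q\to S=\C[\varepsilon]/(\varepsilon^2)$ is constant.

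Suppose first that $\varepsilon$ is odd, and write $t_i=\varepsilon\psi_i$. The classes $\theta^{g-1}\xi_i$ are linearly independent. Looking at their coefficients in Lemmas~\ref{lem:F} and~\ref{lem:decay}, we find that $\psi_i(t')^{g-1}H\in\cO$. At each node, the function $(t')^{g-1}H$ takes a nonzero value on one branch and vanishes on the other. Hence $\psi_i(\sigma_j)=0$ for all $j$. Since $\deg\psi_i\leq N-2$, we have $\psi_i=0$.

Suppose next that $\varepsilon$ is even, and write the lift as $(t+\varepsilon\dot t,\ t_\omega+\varepsilon\dot t_\omega)$. Let $H_S$ and $\jj_S$ be the corresponding series and ideal. By Lemma~\ref{lem:decay}, $\jj_S^gH_S\subset\cO_S$. Near $\sigma_j$, the Morse lemma gives a formal coordinate $s$ in which
$$R^2=s^2+\varepsilon c,\qquad c=2t(\sigma_j)\dot t(\sigma_j).$$
With $u=R+s$ and $v=R-s$, the completed local ring is $S[[u,v]]/(uv-\varepsilon c)$, and $\jj_S=(u,v)$.

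We may assume that the pole of $H$ is on the branch $u=0$. Write
$$v^gH_S=\phi(v)+u\,\psi(u),$$
where $\phi$ and $\psi$ are power series over $S$. The pole has order $g-1$, so $\phi'(0)$ is a unit. Now map to $S((u))$ by $v\mapsto\varepsilon c/u$. Since $g\geq2$, the left hand side goes to zero. The coefficient of $u^{-1}$ on the right is $\varepsilon c\,\phi'(0)$, so $c=0$. Thus $\dot t$ vanishes at the $N-1$ points $\sigma_j$, and $\dot t=0$.

It follows that $H_S=H(1+\varepsilon h)$ for a rational function $h$ on $C_t$, and that $dh=-\dot t_\omega\,d\sigma/R$. On the $z$-sphere this differential has at most simple poles. Hence $h$ has no poles, so it is constant, and $\dot t_\omega=0$.
\end{proof}

\section{Properties and examples}

\subsection{Finite type}
The results above constrain the Donaldson invariants of all fibered surfaces.

\begin{corollary}\label{cor:finite}
Let $X$ be a fibered surface with smooth fiber $\Sigma$, and let $\spect$ be an insertion supported away from $\Sigma$. For even classes $f_1,\dots,f_m\in\bA$, there are polynomials $p_\varphi$ such that
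$$\Phi_X\bigl(e^{x_1f_1+\dots+x_mf_m},\spect\bigr)=\sum_\varphi p_\varphi(x)\,e^{x_1\varphi(f_1)+\dots+x_m\varphi(f_m)}.$$
Here $\varphi$ runs over the finite set described in Theorem~\ref{thm:spec}. At the simple points from Theorem~\ref{thm:cheb}, the polynomial $p_\varphi$ is constant.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:trace} and Theorem~\ref{thm:ring}, the functional $\Phi_X(\,\cdot\,,\spect)$ factors through the finite-dimensional algebra $A_q$. We decompose this algebra into its local factors.
\end{proof}

\subsection{Examples}

\begin{example}
If $g=1$, then $M$ is a point and $A_q=\C$. The only solution has $\beta^2=-q$ and $H=z^d$. So on an elliptic surface, in the presence of any insertions disjoint from a fiber, the point classes act as the coefficients of a Chebyshev polynomial. For instance, $c_2(V)/[x_0]$ acts as $Nq$. This is a simple type property in every rank.
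\end{example}

\begin{example}
Let $N=2$. On a smooth curve $C_t$, a solution $H$ would be a unit. The difference of the two points at infinity has order two, so there is no unit with a pole of odd order $d$. Hence the spectrum consists of the $2g-1$ points of Theorem~\ref{thm:cheb}. For $q=(-1)^g$, Equations~\eqref{eq:beta} and~\eqref{eq:alpha} show that the pair $(\alpha,\,-4c_2(V)/[x_0])$ takes the values
$$(4r,-8)\ \text{ for $r$ odd},\qquad(4ir,8)\ \text{ for $r$ even},\qquad|r|\leq g-1.$$
These are the eigenvalues found in \cite{Mu}.
\end{example}

\begin{example}\label{ex:three}
Let $N=3$, $d=1$, $g=2$ and $q=-1$. Put $s=\sigma-1/3$, and take
$$t=s^2(s+1)+2=\sigma^3-\frac{\sigma}{3}+\frac{56}{27}.$$
Then $R=s\varrho$, where $\varrho^2=(s+1)(s^3+s^2+4)$. The curve $C_t$ has one node, and its normalization has genus one. The function
$$H=\frac{s^2+s+2+\varrho}{2s}$$
satisfies $H\bar H=1$, because $(s^2+s+2)^2-\varrho^2=4s^2$. Its only finite pole is a simple one, on one branch of the node. So $(t,H)$ is a point of the spectrum, although $t$ is not a Chebyshev polynomial. In particular, the relations satisfied by the point classes in genus one need not hold in higher genus, even up to nilpotents.
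\end{example}

\subsection{Comparison with other approaches}\label{sec:compare}
At $q=0$, the relations \eqref{eq:comm} are a form of the generalized Mumford relations, whose completeness is due to Earl and Kirwan \cite{EK}. Lemma~\ref{lem:hall}(a) follows their stratification argument, which goes back to \cite{AB}. The deformed relations resemble those of Batyrev for toric varieties \cite{Ba}. Elementary modifications along a fiber were used by Langton \cite{La} to prove properness. For modifications at a point, push-forward formulas like Lemma~\ref{lem:point} appear in the work of Negu\c{t} \cite{Neg}, and Equation~\eqref{eq:ds} is a version of Nekrasov's $qq$-character equation \cite{Nek}.

In physics, the Chebyshev curves are the vacua studied by Douglas and Shenker \cite{DSh}. Mari\~no and Moore \cite{MM} predicted that they govern the $SU(N)$ Donaldson invariants of four-manifolds of simple type. Example~\ref{ex:three} shows that other points of the discriminant contribute for $\Sigma\times\P^1$.

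The spaces $Q_k$ are spaces of quasimaps from $\P^1$ to $M$, analogous to those in \cite{CKM}. Thus $A$ is the quasimap version of the quantum cohomology of $M$. Wall-crossing theorems relate quasimaps to stable maps for affine GIT quotients \cite{Zh} and for moduli of sheaves on surfaces \cite{Nes}. We expect the first half of Conjecture~\ref{conj} to follow from the analogous theorem for sheaves on a curve, but we have not proved that theorem here. The second half calls for a comparison of the algebraic invariants with Kronheimer's \cite{Kr}. Given such a comparison, Theorem~\ref{thm:cheb} would supply, in every rank, one-dimensional eigenspaces of the kind on which the sutured theories in \cite{KM} and \cite{DIS} are built.

Finally, Heegaard Floer theory takes place in the symmetric products of $\Sigma$. The form of \eqref{eq:H} suggests that the rank $N$ theory involves one symmetric product for each node.

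\begin{question}
Is the dimension of the local factor of $A_q$ at the point \eqref{eq:H} equal to
$$\prod_{j=1}^{N-1}\dim H^*\bigl(\operatorname{Sym}^{g-1-|r_j|}\Sigma\bigr)\,?$$
\end{question}

Theorem~\ref{thm:cheb} confirms this when every $|r_j|$ is equal to $g-1$.

\end{document}
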